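\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{eucal}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\KK}{\mathscr K}
\newcommand{\LL}{\mathscr L}
\newcommand{\muhom}{\mu\mathit{hom}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Families of knots and their conormal tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the monodromy that families of Legendrian conormal tori induce on
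sheaves with $\Z_2$--coefficients. We use it to show that the conormal
construction is injective on every homotopy group of the space of knots in
$\R^3$. For $\pi_0$, this removes the mirror ambiguity from the theorem of
Shende and of Ekholm, Ng and Shende. For $\pi_1$, it says that a loop of
knots is contractible as soon as its loop of conormal tori is. This includes
the full rotation of a knot, which acts trivially on the knot group and which
we detect by a cup square on a closed $4$--manifold.
\end{abstract}

\section{Introduction}

Some acquaintance with microlocal sheaf theory \cite{KS} is needed to read
this paper; the three facts that we take from it are stated in section
\ref{sec:sheaves}. The coefficient field is $\kk=\Z_2$ throughout. Over this
field every rank one local system is constant, and the group ring of a link
group has no units besides the group elements. We will use both facts.

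Let $\KK$ be the space of smooth links in $\R^3$, and let $\LL$ be the space
of closed Legendrian surfaces in the unit cotangent bundle $S^*\R^3$. Neither
the links nor the surfaces carry orientations or parametrizations. The unit
conormal bundle of a link is a union of Legendrian tori, so we have a map
\[\kappa\colon\KK\to\LL.\]
The problem we address is whether $\kappa$ loses any homotopy classes.

Shende \cite{shende} proved with sheaves that two knots with Legendrian
isotopic conormals are either isotopic or mirror images of each other.
Ekholm, Ng and Shende \cite{ENS} gave a proof with holomorphic curves. The
mirror case is excluded there if the isotopy respects parametrizations of the
tori, but it is left open in general. For one parameter families, Okamoto and
Poppr \cite{OP} recently computed the monodromy on degree $0$ Legendrian
contact homology in terms of the cord algebra. They obtained an infinite
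family of loops of knots whose conormal loops are not contractible. To our
knowledge, no result covering all loops was known. Theorem \ref{thm:main}
below solves the problem for knots, in every degree.

The idea of detecting loops by their monodromy comes from K\'alm\'an's work on Legendrian torus knots
\cite{kalman}. He attached to a loop its monodromy on a $\Z_2$--coefficient
invariant, and he bounded the order of the loop from below by testing the
monodromy on an augmentation built for the purpose. Like Casals and Gao
\cite{CG}, we use sheaves in place of augmentations. In section
\ref{sec:conormal}, we transport local systems on a link exterior along an
arbitrary family of Legendrians. In section \ref{sec:loops}, we recall what
is known about the topology of $\KK$. Section \ref{sec:pi0} treats $\pi_0$.
Its passage from sheaves to the link group is Shende's; what we add is that
the isotopy has to preserve the orientations of the tori. In section
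\ref{sec:pi1}, we turn a null-homotopy of a conormal loop into a closed
$4$--manifold over which all locally constant complexes extend. One test
object then shows that the loop acts trivially on the link group. This leaves
a single loop, the full rotation, and a second test object rules it out. The
higher homotopy groups are dealt with by an elementary argument in section
\ref{sec:pik}. Together, these sections prove the following.

\begin{theorem}\label{thm:main}
The map $\kappa$ is injective on $\pi_0$. For every link $L$, it is injective
on $\pi_1(\KK,L)$. If $L$ is non-split, in particular if $L$ is a knot, then
it is injective on $\pi_k(\KK,L)$ for all $k\ge1$.
\end{theorem}

We make no claim about $\pi_k$, $k\ge2$, at a split link. The statement about
$\pi_0$ contains the

\begin{cor}
The conormal torus of a chiral knot is not Legendrian isotopic to the
conormal torus of its mirror image.
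\end{cor}

By the statement about $\pi_1$, a loop of links has the same order as its
conormal loop. For instance, K\'alm\'an's loop $\Omega_{p,q}$ has order $2p$
as a loop of smooth torus knots \cite{kalman}, so its conormal loop has order
$2p$ too. Proposition \ref{prop:motions} gives another case:

\begin{cor}
If the conormal torus of a nontrivial knot is rotated once about an axis of
$\R^3$, then the resulting element of $\pi_1(\LL)$ has order exactly $2$.
\end{cor}

\section{\boldmath Monodromy of sheaves with $\Z_2$--coefficients}
\label{sec:sheaves}

We write $D(M)$ for the bounded derived category of sheaves of $\kk$--vector
spaces on the manifold $M$. Stalks may be infinite dimensional. A complex is
\emph{locally constant} if its cohomology sheaves are, and it is a
\emph{local system} if moreover it is concentrated in degree $0$. Locally
constant complexes extend uniquely over collars, and we will so extend them
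without comment. If $A\subset M$ is locally closed and $W$ is a complex on
$A$, then $W_A$ is its extension by zero. For a properly embedded Legendrian
$\Lambda\subset S^*M$, the full subcategory $D_\Lambda(M)$ consists of the
complexes whose singular support lies in the union of the zero section and
the cone over $\Lambda$.

Let $B$ be an open interval or an open disc, with base point $b_0$. Let
$(\Lambda_b)_{b\in B}$ be a family of closed Legendrian surfaces in
$S^*\R^3$, smooth up to the boundary of $B$. There is a unique Legendrian
$\hat\Lambda\subset S^*(\R^3\times B)$ which is mapped diffeomorphically onto
$\bigcup_b\Lambda_b\times\{b\}$ by forgetting the $B$--component of a
covector. We call it the \emph{movie} of the family.

\begin{theorem}[Guillermou--Kashiwara--Schapira]\label{thm:GKS}
There is a closed round ball $Q\subset\R^3$, centered at the origin and
containing the fronts of all $\Lambda_b$ in its interior, and there is a
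triangulated functor
\[D_{\Lambda_{b_0}}(\R^3)\to D_{\hat\Lambda}(\R^3\times B),\qquad
F\mapsto\hat F,\]
given by convolution with a kernel, with the following properties.
\begin{enumerate}[(1)]
\item For each $b$, the functor $\Phi_b\colon F\mapsto\hat F|_{\R^3\times\{b\}}$
is an equivalence from $D_{\Lambda_{b_0}}(\R^3)$ to $D_{\Lambda_b}(\R^3)$, and
$\Phi_{b_0}$ is the identity.
\item Near $(\R^3\setminus\inter Q)\times B$, the complex $\hat F$ is
naturally isomorphic to the pull-back of $F$.
\end{enumerate}
\end{theorem}

To get this from \cite[section 3]{GKS}, extend the family along the segments
issuing from $b_0$ to a family of compactly supported contactomorphisms. That
paper allows any contractible parameter space, and its kernel agrees with the
kernel of the identity outside of a compact subset of $\R^3$. For any
manifold $P$, the same kernel defines a triangulated functor
$D(\R^3\times P)\to D(\R^3\times B\times P)$. It sends $F\boxtimes\kk_P$ to
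$\hat F\boxtimes\kk_P$, it restricts to the identity at $b_0$, and it
satisfies (2).

\begin{lemma}\label{lem:muhom}
\begin{enumerate}[(1)]
\item If $F,G\in D_\Lambda(M)$, then $\muhom(F,G)$ defines a locally constant
complex on $\Lambda$. It is functorial, and its formation commutes with
restriction to open subsets of $M$.
\item Let $U\subset M$ be open with smooth boundary $T$, let
$N=M\setminus U$, and let $\Lambda\cong T$ consist of the conormals of $T$
that point into $N$. If $W$ is locally constant near $T$, then on $\Lambda$
we have natural isomorphisms
\[\muhom(\kk_U,W_U)\cong W|_T\cong\muhom(\kk_U,W_N)[-1].\]
\end{enumerate}
\end{lemma}

\begin{proof}
Away from the zero section, $\muhom(F,G)$ is supported on the cone over
$\Lambda$, and its singular support lies in the conormal bundle of that cone
\cite[Corollaries 5.4.10 and 6.4.3]{KS}. This gives (1). As to (2), the
complex $R\mathscr Hom(\kk_U,W_U)$ is the push-forward of
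$\muhom(\kk_U,W_U)$ to $M$, and it receives a natural map from $W$. By
adjunction we get a map from $W|_T$ to $\muhom(\kk_U,W_U)|_\Lambda$. That
this is an isomorphism is a local statement, and for a half-space and a
constant $W$ it is the standard computation. The second isomorphism comes
from the triangle $W_U\to W\to W_N$, whose middle term has no singular
support off the zero section.
\end{proof}

Now let $M$ be oriented, and let $F\in D_\Lambda(M)$ be \emph{simple}, i.e.\
let its microlocal stalks have total dimension one. It is enough to know this
at one point of each component of $\Lambda$ \cite[section 7.5]{KS}. Near a
point where the front projection is an immersion, $\Lambda$ maps onto a
co-oriented hypersurface $S$, and this gives $\Lambda$ an orientation $o$. At
the same point, $F$ is microlocally isomorphic to $\kk_S[d]$ for some integer
$d$ \cite[Proposition 6.6.1]{KS}.

\begin{lemma}\label{lem:orient}
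If the front of $\Lambda$ is generic, then $(-1)^do$ extends to an
orientation of all of $\Lambda$.
\end{lemma}

\begin{proof}
Outside of a set of codimension two, the only singularities of the projection
are cusp edges. The function $d$ is a Maslov potential: it is locally
constant where it is defined and it jumps by $\pm1$ across a cusp edge
\cite[section 7.5]{KS}. In the local model $(u,v)\mapsto(u^2,u^3,v)$ of a
cusp edge, $o$ is pulled back by the map $(u,v)\mapsto(u^2,v)$, whose
Jacobian changes sign with $u$. So $o$ and $(-1)^d$ change sign together.
\end{proof}

\section{Conormals of links}\label{sec:conormal}

\begin{defn}
For a link $L$ and a small $\epsilon>0$, let $N$ be the closed
$\epsilon$--neighborhood of $L$, let $T=\partial N$, and let
$U=\R^3\setminus N$. We denote by $\Lambda(L)$ the set of unit conormals of
$T$ that point into $N$, and we identify it with $T$. The \emph{group} of $L$
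is $\pi=\pi_1(U,*)$, where $*$ is a point far away from $L$.
\end{defn}

The geodesic flow for time $-\epsilon$ is a contactomorphism and it takes
$\kappa(L)$ to $\Lambda(L)$. A single $\epsilon$ works for a compact family
of links. Therefore we may and will study $\Lambda(L)$ in place of
$\kappa(L)$.

\begin{lemma}\label{lem:strata}
Let $F\in D_{\Lambda(L)}(\R^3)$.
\begin{enumerate}[(1)]
\item The complexes $F|_U$ and $F|_N$ are locally constant. Conversely, any
complex with this property belongs to $D_{\Lambda(L)}(\R^3)$.
\item We have $F|_U=0$ if and only if the stalk $F_*$ vanishes.
\item We have $F|_N=0$ if and only if $\Hom(F,G)=0$ for all
$G\in D_{\Lambda(L)}(\R^3)$ with $G_*=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Off $T$, the complex $F$ is locally constant. Near a point of $T$, it is
pulled back from a transverse interval \cite[Proposition 5.4.5]{KS}. The
conormal pointing into $U$ is not in the singular support, which says that
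the stalk on $T$ maps isomorphically to the nearby stalks in $N$. Hence $F|_N$
is locally constant. The converse follows from the triangle
$F_U\to F\to F_N$. Statement (2) holds because $U$ is connected. In (3), the
complexes $G$ are supported on $N$, so $\Hom(F,G)=\Hom(F|_N,G|_N)$, and
$G=F_N$ is one of them.
\end{proof}

Consider a family $(\Lambda_b)_{b\in B}$ as in section \ref{sec:sheaves}.
Assume that over some open set $B_0\subset B$ which contains $b_0$, we have
$\Lambda_b=\Lambda(L_b)$ for a smooth family of links $L_b$. Nothing is
assumed about the other members of the family. We write $L=L_{b_0}$, we take
$*\in\partial Q$, and we let $\hat U,\hat N,\hat T\subset\R^3\times B_0$ be
the unions of the sets $U_b,N_b,T_b$. Over $B_0$, the movie consists of the
conormals of $\hat T$ that point into $\hat N$. Let $\hat E$ be the image of
$E=\kk_U$ under the functor of Theorem \ref{thm:GKS}.

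\begin{prop}\label{prop:transport}
Let $P$ be a point or $S^2$. To each locally constant complex $V$ on
$U\times P$ one can functorially assign locally constant complexes $W$ on
$\hat U\times P$ and $W^\Lambda$ on $\hat\Lambda\times P$, so that the
following hold by way of natural isomorphisms.
\begin{enumerate}[(a)]
\item Over $b_0$, the complex $W$ is $V$.
\item On $\partial Q\times B_0\times P$, it is the pull-back of
$V|_{\partial Q\times P}$.
\item Over $B_0$, the complex $W^\Lambda$ is $W|_{\hat T\times P}$.
\end{enumerate}
Furthermore,
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item if $P$ is a point and $b\in B_0$, then $V\mapsto W|_{U_b}$ is an
equivalence between the categories of local systems on $U$ and on $U_b$;
\item the restriction of $\hat E$ to $\R^3\times B_0$ is $\kk_{\hat U}$;
\item if $A$ is a local system on $N$, then $A|_T$ extends to a locally
constant complex on $\hat\Lambda$ whose restriction to $T_b$ extends to a
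locally constant complex on $N_b$, for each $b\in B_0$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $P$ be a point, and let $b\in B_0$. The equivalence $\Phi_b$
commutes with taking the stalk at $*$. By Lemma \ref{lem:strata}, it
therefore restricts to an equivalence between the complexes that vanish on
$U$ and on $U_b$, and to another between those that vanish on $N$ and on
$N_b$. Thus for $F=V_U$, the complex $\hat F$ vanishes on $\hat N$. It is
locally constant on $\hat U$, because the front of the movie misses $\hat U$.
So over $B_0$ we have $\hat F=W_{\hat U}$, with $W$ locally constant. Claims
(a) and (b) are contained in Theorem \ref{thm:GKS}. Local systems are
recognized by their stalks at $*$, which gives (d). If $V=\kk$, then $W$ is a
rank one local system, hence constant, and this is (e).

For $P=S^2$, we apply the kernel to $F=V_{U\times P}$. The cohomology sheaves
of $V$ are pulled back from $U$, since $P$ is simply connected. So $\hat F$
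is an iterated extension of shifts of complexes $\hat G\boxtimes\kk_P$, where
$G$ is of the kind just considered. It follows that
$\hat F\in D_{\hat\Lambda\times P}(\R^3\times B\times P)$, and that again
$\hat F=W_{\hat U\times P}$ over $B_0$, with (a) and (b) satisfied.

In both cases we put $W^\Lambda=\muhom(\hat E\boxtimes\kk_P,\hat F)$. By
Lemma \ref{lem:muhom} and (e), this is locally constant and satisfies (c).
Finally, for $F=A_N$ the complex $\hat F$ vanishes on $\hat U$. Over $B_0$ it
is the extension by zero of a complex on $\hat N$, which is locally constant
by the proof of Lemma \ref{lem:strata}(1). So $\muhom(\hat E,\hat F)[-1]$ has
the property required in (f), by Lemma \ref{lem:muhom}.
\end{proof}

\section{Loops of links}\label{sec:loops}

A loop of links based at $L$ extends to a compactly supported ambient
isotopy, whose final map acts on $\pi$. This defines the \emph{Dahm
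homomorphism}
\[\delta\colon\pi_1(\KK,L)\to\Aut(\pi).\]
The orbit map $SO(3)\to\KK$ of $L$ takes the generator of $\pi_1(SO(3))$ to a
class $\varrho$, the \emph{full rotation}. The two propositions of this
section are known, and we record them in the form that we need.

\begin{prop}\label{prop:motions}
Let $L$ be non-split.
\begin{enumerate}[(1)]
\item If $L$ is not the unknot, then the orbit map is an isomorphism on
$\pi_k$ for all $k\ge2$, and the kernel of $\delta$ has two elements, $1$ and
$\varrho$.
\item If $L$ is a round unknot, then its component in $\KK$ is homotopy
equivalent to its orbit $SO(3)/O(2)=\R P^2$, and $\delta$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
The homotopy equivalence in (2) is one of the forms of the Smale conjecture
\cite[Appendix]{smale}. The nontrivial loop turns the circle over, so it
inverts the meridian.

For (1), write $S^3=\R^3\cup\{\infty\}$ and $X=S^3\setminus\inter N$. This
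manifold is irreducible and aspherical, and its boundary is incompressible.
The group $\Diff^+(S^3,\infty)$ is homotopy equivalent to $SO(3)$
\cite{smale}, and it fibers over the component of $L$ in $\KK$. The fiber is
the stabilizer $H$ of $L$, which is homotopy equivalent to a union of
components of $\Diff^+(X,\infty)$. By the exact sequence of this fibration,
it suffices to see that the components of $\Diff^+(X,\infty)$ are
contractible and that its $\pi_0$ injects into $\Aut(\pi)$.

The components of $\Diff(X\ \mathrm{rel}\ \partial X)$ are contractible
\cite{hatcher,ivanov,smale}, and the identity component of the diffeomorphism
group of a torus retracts onto the translations \cite{EE}. Hence
$\pi_k\Diff(X)=0$ for $k\ge2$, and a loop in $\Diff(X)$ is determined by the
tracks of points in the boundary tori. By incompressibility, it is determined
by the track of $\infty$ in $\pi$. So $\Diff^+(X,\infty)$ has contractible
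components. An element of it that acts trivially on $\pi$ is homotopic to the
identity, hence isotopic to it \cite[Theorem 7.1]{wald}. The track of
$\infty$ under this isotopy is central in $\pi$. The center of $\pi$ is
generated by orbits of circle actions on $X$ \cite{BM}, so the isotopy can be
corrected to one that fixes $\infty$.
\end{proof}

Every link is the split union of its maximal non-split sublinks, called its
\emph{factors}, and their isotopy classes determine the link. Its group is
the free product of the groups of the factors. The \emph{Fouxe-Rabinovitch
group} of a free product is generated by the automorphisms that conjugate one
free factor by an element of another and fix the remaining ones.

\begin{prop}[Boyd--Bregman \cite{BB}]\label{prop:split}
Let $L_1,\ldots,L_n$ be the factors of $L$. The classes in $\pi_1(\KK,L)$
that return each factor to itself form a group
$FR\rtimes\prod_i\pi_1(\KK,L_i)$. Here $\pi_1(\KK,L_i)$ moves $L_i$ in a ball
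disjoint from the other factors, and $\delta$ maps $FR$ isomorphically onto
the Fouxe-Rabinovitch group of $\pi$.
\end{prop}

\section{\boldmath $\kappa$ is injective on $\pi_0$}\label{sec:pi0}

Let a Legendrian isotopy connect $\Lambda(L)$ to $\Lambda(L')$. We
parametrize it by an open interval $B$ and make it constant on the two ends
of $B$, whose union is $B_0$. The base point lies in the end that belongs to
$L$. After a small perturbation away from $B_0$, the front of the movie is
generic. The isotopy induces a diffeomorphism $h\colon T\to T'$, well defined
up to isotopy. We orient $T$ and $T'$ as the boundaries of $N$ and $N'$.

\begin{prop}\label{prop:h}
\begin{enumerate}[(1)]
\item There is an isomorphism $\psi\colon\pi\to\pi'$ whose restriction to the
fundamental group of each component of $T$ agrees, up to conjugation, with
the map induced by $h$.
\item The map $h$ takes meridians to meridians.
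\item The map $h$ preserves orientation.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) we follow \cite{shende}. Proposition \ref{prop:transport}(b) and (d)
provide an equivalence $\Psi$ from $\kk[\pi]$--modules to
$\kk[\pi']$--modules that commutes with the forgetful functors. The ring of
natural endomorphisms of the forgetful functor is the group ring. So $\Psi$
is transport along a ring isomorphism $\psi\colon\kk[\pi]\to\kk[\pi']$. Link
groups are locally indicable \cite{HS}, so the only units in these rings are
the group elements \cite{higman}. Hence $\psi$ restricts to an isomorphism
$\pi\to\pi'$.

The movie is diffeomorphic to $T\times B$. By comparing the restrictions of
$W^\Lambda$ to its two ends, we get an isomorphism
\[V|_T\cong h^*\big((\Psi V)|_{T'}\big),\]
natural in the local system $V$. Fix a point $t$ in a component $T_i$ of $T$,
and paths from $*$ to $t$ and to $h(t)$. The paths define maps $\iota$ and
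$\iota'$ from the fundamental groups of $T_i$ and $h(T_i)$ to $\pi$ and
$\pi'$. They also turn the stalk at $t$ of our isomorphism into a natural
automorphism of the forgetful functor. This is a unit $u$ of $\kk[\pi']$,
i.e.\ an element of $\pi'$. The isomorphism intertwines holonomies, so
$u\,\psi(\iota a)\,u^{-1}=\iota'(h_*a)$ for all $a\in\pi_1(T_i,t)$.

For (2), let $A$ be the local system on $N$ which is the regular
representation of $\pi_1\cong\Z$ on each component. By Proposition
\ref{prop:transport}(f), the local system $h_*(A|_T)$ extends over $N'$. So
the preimage under $h$ of a meridian of $N'$ acts trivially on $A$. This
simple closed curve is then null-homotopic in $N$, and so it is a meridian.

For (3), recall from Proposition \ref{prop:transport}(e) that $\hat E$ is
$\kk_{\hat U}$ over \emph{both} ends of $B$, with no shift in degree. In
particular $\hat E$ is simple, and the integer $d$ of Lemma \ref{lem:orient}
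has the same value on $T\times B_0$ at one end as on $T'\times B_0$ at the
other. By that lemma, the movie has an orientation which restricts to $o$ at
both ends. At either end, $o$ is obtained by the same rule from the boundary
orientation of the tori and the orientation of $B$. Hence $h$ preserves the
boundary orientations.
\end{proof}

\begin{theorem}\label{thm:pi0}
The links $L$ and $L'$ are isotopic.
\end{theorem}

\begin{proof}
Assume first that $L$ is non-split. A link is split exactly when its group is
a nontrivial free product, and it is the unknot exactly when its group is
$\Z$. As $\pi\cong\pi'$, we may assume that $L$ and $L'$ are both non-split
and different from the unknot. Their exteriors $X,X'\subset S^3$ are then
aspherical and irreducible, with incompressible boundary. By Proposition
\ref{prop:h}(1) and asphericity, $h$ extends to a map $X\to X'$ that induces
$\psi$. By Waldhausen's theorem \cite[Theorem 6.1]{wald}, this map is
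homotopic rel boundary to a homeomorphism, which we may take to be smooth.
(The exceptional case of that theorem, where all of $\partial X$ goes to one
boundary component of a product, cannot occur since $h$ is bijective.) By
Proposition \ref{prop:h}(2) and (3), it extends to an orientation preserving
diffeomorphism of $S^3$ that takes $L$ to $L'$. So the links are isotopic.

In general, the Legendrian isotopy matches the components of $L$ with those
of $L'$, and it restricts to any sublink. By the first case, each non-split
sublink of either link is isotopic to the matching sublink of the other. So
the factors of $L$ are matched with isotopic factors of $L'$.
\end{proof}

\section{\boldmath $\kappa$ is injective on $\pi_1$}\label{sec:pi1}

\begin{theorem}\label{thm:pi1}
Let $\gamma=(L_b)_{b\in S^1}$ be a loop of links based at $L=L_1$. If the
loop $\Lambda(L_b)$ is contractible in $\LL$, then $\gamma$ is contractible
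in $\KK$.
\end{theorem}

We write the null-homotopy as a smooth family over $B=\{\,|b|<2\,\}$, so that
$\Lambda_b=\Lambda(L_{b/|b|})$ on $B_0=\{\,1/2<|b|<2\,\}$, and we let
$b_0=1$. Let $D^2$ be the closed unit disc. Put $Y_b=Q\setminus\inter N_b$
and $Y=Y_1$, so that $\pi_1(Y,*)=\pi$. The union $\mathscr Y$ of the $Y_b$,
$b\in S^1$, is a compact $4$--manifold. Its boundary consists of
$\partial Q\times S^1$ and the union of the tori $T_b$. The latter is also
the boundary of $\mathscr T$, the part of the movie that lies over $D^2$.

\begin{defn}
The \emph{$4$--manifold of the null-homotopy} is the closed manifold
\[Z=\mathscr Y\cup\mathscr T\cup(\partial Q\times D^2).\]
\end{defn}

The next proposition is all that we will retain from the fact that the
null-homotopy is Legendrian.

\begin{prop}\label{prop:extend}
Let $P$ be a point or $S^2$. Every locally constant complex on $Y\times P$ is
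the restriction of a locally constant complex on $Z\times P$.
\end{prop}

\begin{proof}
Given $V$, Proposition \ref{prop:transport} provides a complex $W$ on
$\mathscr Y\times P$ which restricts to $V$, and a complex $W^\Lambda$ on
$\mathscr T\times P$. On $\partial Q\times D^2\times P$ we take the pull-back
of $V|_{\partial Q\times P}$. By (b) and (c) of that proposition, these are
isomorphic along the common boundaries. Thicken $\mathscr Y\times P$ and the
union of the other two pieces to open sets $O_1$ and $O_2$. We have complexes
$W_1$ and $W_2$ on them, both of which restrict to the same $W_{12}$ on
$O_1\cap O_2$. The cone of the map
$(W_{12})_{O_1\cap O_2}\to(W_1)_{O_1}\oplus(W_2)_{O_2}$ restricts to $W_i$ on
$O_i$.
\end{proof}

\begin{cor}\label{cor:dahm}
The map $\pi\to\pi_1(Z)$ is injective, and $\delta(\gamma)$ is the identity.
\end{cor}

\begin{proof}
The regular representation of $\pi$ extends to a representation of
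$\pi_1(Z)$, which proves the first claim. In $\pi_1(\mathscr Y)$, the
automorphism $\delta(\gamma)$ is conjugation by the loop $s=\{*\}\times S^1$
or by its inverse. This loop bounds the disc $\{*\}\times D^2$ in $Z$. So
$a$ and $\delta(\gamma)(a)$ have the same image in $\pi_1(Z)$ for all
$a\in\pi$.
\end{proof}

The full rotation lies in the kernel of $\delta$, so the regular
representation is not enough to detect it. Our second test object will be a
complex of length three.

\begin{defn}
A \emph{tower} on a manifold $M$ is a complex $V$ whose cohomology sheaves
are $\kk_M$ in degrees $0$, $-1$ and $-2$, and zero otherwise. Its
\emph{classes} $w_1,w_2\in H^2(M;\kk)$ are the connecting morphisms
$H^0(V)\to H^{-1}(V)[2]$ and $H^{-1}(V)\to H^{-2}(V)[2]$.
\end{defn}

\begin{lemma}\label{lem:tower}
A tower with classes $w_1,w_2$ exists if and only if $w_1w_2=0$.
\end{lemma}

\begin{proof}
Define $V_1$ by the triangle $\kk[1]\to V_1\to\kk\xrightarrow{w_1}\kk[2]$.
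The towers in question are the fibers of those morphisms $V_1\to\kk[3]$ whose
restriction to $\kk[1]$ is $w_2$. In the exact sequence
\[\Hom(V_1,\kk[3])\to\Hom(\kk[1],\kk[3])\to\Hom(\kk[-1],\kk[3]),\]
the second map is multiplication by $w_1$ from $H^2(M;\kk)$ to $H^4(M;\kk)$.
\end{proof}

\begin{prop}\label{prop:square}
There is a class $z\in H^2(Z;\kk)$ with $z^2=0$ which is nonzero on the
sphere $\Sigma=\partial Q\times\{0\}$.
\end{prop}

\begin{proof}
Radial projection from a point of $L$ maps $Y$ to a $2$--sphere, and it has
degree one on $\partial Q$. Let $c\in H^2(Y;\kk)$ be the pull-back of the
generator. Then $c^2=0$, and $c$ is nonzero on $\partial Q$. Let $P=S^2$, and
let $f$ be the generator of $H^2(P;\kk)$. On $Y\times P$ we have $(c+f)^2=0$,
so there is a tower with both classes equal to $c+f$.

Extend it over $Z\times P$ by Proposition \ref{prop:extend}. The cohomology
sheaves of the extension are rank one local systems, hence constant, so the
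extension is a tower. Its classes restrict to $c+f$ on $Y\times P$. Thus they
have the form $z_1+f$ and $z_2+f$, where $z_i\in H^2(Z;\kk)$ restricts to
$c$. By Lemma \ref{lem:tower},
\[0=(z_1+f)(z_2+f)=z_1z_2+(z_1+z_2)f.\]
The two summands lie in different K\"unneth components. Therefore $z_1=z_2$
and $z_1^2=0$. Finally, $\Sigma$ is homotopic to $\partial Q\subset Y$, so
$z=z_1$ is nonzero on it.
\end{proof}

The only purpose of the factor $P$ was to force the equality $z_1=z_2$. We
now play the proposition against the second Stiefel--Whitney class. That
rotations about a sphere meet a mod $2$ obstruction is a classical theme; see
Gluck \cite{gluck} and Hendriks \cite{hendriks}.

\begin{prop}\label{prop:rotation}
If $L$ is non-split and not the unknot, then the conormal loop of $\varrho$
is not contractible.
\end{prop}

\begin{proof}
Assume that it is, and form $Z$. Here $L_b=R_bL$, where $R_b$ is the rotation
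by the angle $\arg b$ about an axis through the origin, and we choose $*$ on
this axis. The map $(x,b)\mapsto(R_bx,b)$ identifies $Y\times S^1$ with
$\mathscr Y$. In these terms, $\partial Q\times D^2$ is attached by the Gluck
twist $(x,b)\mapsto(R_bx,b)$.

The bundle $\mathscr T\to D^2$ is trivial. So for each component $T_i$ of
$T$, a copy of $T_i\times D^2$ is attached to $T_i\times S^1$ by a based loop
in $\Diff(T_i)$. Up to homotopy this is a loop of translations \cite{EE},
determined by the track $a_i\in\pi_1(T_i)$ of a point. The boundary of the
disc $\{\text{point}\}\times D^2$ represents $a_is$ in
$\pi_1(Y\times S^1)=\pi\times\Z$, up to conjugation. As $s$ is trivial in
$\pi_1(Z)$, so is $a_i$. By Corollary \ref{cor:dahm}, $a_i$ is trivial in
$\pi$, and by incompressibility it is trivial in $\pi_1(T_i)$. Hence we may
assume that $T\times D^2$ is attached by the identity.

This shows that $Z$ is obtained from $\partial(Y\times D^2)$ by a Gluck twist
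along $\Sigma$. The manifold $\partial(Y\times D^2)$ is a hypersurface in
$\R^5$, so it is spin. The Gluck twist interchanges the two spin structures
of $S^2\times S^1$. Thus $Z\setminus\Sigma$ has a spin structure that does
not extend across $\Sigma$, and the second Stiefel--Whitney class of $Z$ is
Poincar\'e dual to $\Sigma$. By Wu's formula, every $z\in H^2(Z;\kk)$
satisfies $\langle z^2,[Z]\rangle=\langle z,[\Sigma]\rangle$. This
contradicts Proposition \ref{prop:square}.
\end{proof}

\begin{remark}
For a round unknot rotating about its own axis, the loop is constant. In that
case $a_1$ is the longitude, which is trivial in $\pi$ but not in
$\pi_1(T)$. So incompressibility is really needed in the proof.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
By Corollary \ref{cor:dahm}, $\delta(\gamma)=1$. If $L$ is non-split, then
Propositions \ref{prop:motions} and \ref{prop:rotation} give $\gamma=1$.

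Let $L$ be split. The null-homotopy shows that $\gamma$ returns each
component to itself, and it restricts to a null-homotopy for every sublink.
Write $\gamma=\gamma'\gamma_1\cdots\gamma_n$ as in Proposition
\ref{prop:split}, with $\gamma'\in FR$. The automorphism $\delta(\gamma')$
acts trivially on the quotient of $\pi$ which is the direct product of the
groups of the factors. Hence each $\delta(\gamma_i)$ is trivial. Then so is
$\delta(\gamma')$, and $\gamma'=1$. Now $\gamma_i$ is the loop obtained from
$\gamma$ by forgetting all factors but the $i$'th. Its conormal loop is
contractible, so $\gamma_i=1$ by the non-split case.
\end{proof}

\section{\boldmath $\kappa$ is injective on $\pi_k$ for $k\ge2$}
\label{sec:pik}

\begin{theorem}\label{thm:pik}
If $L$ is non-split and $k\ge2$, then $\kappa$ is injective on
$\pi_k(\KK,L)$.
\end{theorem}

\begin{proof}
Let $\LL'$ be the space of Legendrian embeddings of the surface
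$\Lambda=\kappa(L)$ whose image is Legendrian isotopic to $\Lambda$. It is a
principal $\Diff(\Lambda)$--bundle over a component of $\LL$. As
$\pi_k\Diff(\Lambda)=0$ for $k\ge2$, the map $\pi_k(\LL')\to\pi_k(\LL)$ is
injective. Rotations act on $S^*\R^3=\R^3\times S^2$, so the composition of
$\kappa$ with the orbit map of $L$ lifts to a map $SO(3)\to\LL'$.

Let $k\ge3$. By Proposition \ref{prop:motions}, the orbit map is an
isomorphism on $\pi_k$, for the round unknot as well as for the other links.
So it suffices to show that $SO(3)\to\LL'$ is injective on $\pi_k$. Follow it
by evaluation at a point of $\Lambda$, and then by the projection to $S^2$.
The result is the standard circle bundle $SO(3)\to S^2$, which is an
isomorphism on $\pi_k$.

Let $k=2$. Then $\pi_2(\KK,L)=0$ unless $L$ is the unknot, which we take to
be round. In that case $\pi_2(\KK,L)=\pi_2(SO(3)/SO(2))$, where $SO(2)$
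rotates $L$ in itself. The fibration $SO(2)\to SO(3)\to S^2$ maps to the
fibration $\Diff(\Lambda)\to\LL'\to\LL$. The boundary map
$\pi_2(S^2)\to\pi_1(SO(2))$ is injective. So is
$\pi_1(SO(2))\to\pi_1\Diff(\Lambda)$, because $SO(2)$ acts on the torus
$\Lambda$ by translation along a longitude. Hence
$\pi_2(S^2)\to\pi_2(\LL)$ is injective.
\end{proof}

Theorems \ref{thm:pi0}, \ref{thm:pi1} and \ref{thm:pik} together make up
Theorem \ref{thm:main}.

\end{document}
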